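\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sn}{{\mathbb S}^{n-1}}
\newcommand{\hn}{\mathcal{H}^{n-1}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^{n-1}}
\newcommand{\sm}{\setminus}
\newcommand{\xy}{^\xi_y}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Blake--Zisserman energy in any dimension]{Compactness and strong minimisers for the Blake--Zisserman energy in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

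\begin{document}

\begin{abstract}
We show that the Blake--Zisserman energy has strong minimisers in every space dimension, extending the planar theorem of Carriero, Leaci and Tomarelli. The result covers energies of any order and Dirichlet conditions. It rests on a compactness theorem that needs no bound on the functions, modelled on that of Chambolle and Crismale in $GSBD$. When the fidelity term vanishes on part of the domain, minimisers still exist if jumps and creases have the same cost, and may fail to exist otherwise.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The weak plate model of Blake and Zisserman~\cite{BZ} is the second order counterpart of the Mumford--Shah model in image segmentation. A datum $g$ on a bounded open set $\Omega\subset\R^n$ is approximated by minimising
\begin{equation}\label{eq:BZ}
(K_0,K_1,u)\mapsto\int_{\Omega\sm(K_0\cup K_1)}\big(|\nabla^2u|^2+\mu|u-g|^2\big)\dx+\alpha\,\hn(K_0)+\beta\,\hn(K_1\sm K_0)\,.
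\end{equation}
Here $0<\beta\le\alpha\le2\beta$, the set $K_0\cup K_1$ is closed in $\Omega$, and $u$ is of class $C^2$ outside it and approximately continuous outside $K_0$. Thus $K_0$ carries the \emph{jumps} of $u$ and $K_1$ its \emph{creases}. The \emph{fidelity} weight $\mu$ is a positive constant in segmentation. In inpainting it vanishes where the image is missing, and for $\mu=0$ one obtains the energy of a brittle plate.

Existence for $n=1$ is due to Coscia~\cite{Cos}. For constant $\mu>0$, Carriero, Leaci and Tomarelli found minimisers of a \emph{weak formulation}, in which the singular set need not be closed, in any dimension~\cite{CLT96}. They proved that these are \emph{strong} solutions, that is, minimisers of~\eqref{eq:BZ}, for $n=2$~\cite{CLT97}. Their later results on Dirichlet conditions and inpainting~\cite{CLT10,CLT12} are also planar, and keep a coercive zeroth order term (see the survey~\cite{CLT15}). To our knowledge two questions have remained open: whether \eqref{eq:BZ} has a minimiser for $n\ge3$, and whether the coercive term can be dropped.

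In both questions the obstacle is that $u$ cannot be truncated, since truncation creates creases. So there is no maximum principle, and the competitors used by De Giorgi, Carriero and Leaci~\cite{DCL} for the Mumford--Shah functional are not available.

We answer both questions, for energies of any order $m\ge2$ (see~\cite{SKW} for such models in dimension one). Let $K_u$ be the union of the jump sets of $u,\nabla u,\dots,\nabla^{m-1}u$. The \emph{multiplicity} of $x\in K_u$ is $\kappa_u(x):=m-j$, where $j$ is the lowest order such that $\nabla^ju$ jumps at $x$. Outside $K_u$ we set $\kappa_u:=1$. Our data are:
\begin{itemize}
\item a non-decreasing function $\phi\colon\{1,\dots,m\}\to(0,\infty)$ with
\begin{equation}\label{eq:sub}
\phi(\min\{m,a+b\})\le\phi(a)+\phi(b)\,;
\end{equation}
\item functions $0\le\mu\in L^\infty(\Omega)$, $g\in L^{2n}(\Omega)$ and $w\in W^{m,\infty}(\R^n)$;
\item an open set $O\subset\Omega$ such that $\Omega\cap\partial O$ is empty or a $C^1$ hypersurface having $O$ on one side.
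\end{itemize}
We study the problem
\begin{equation}\label{eq:strong}
\min_{(K,u)}\Big\{\int_{\Omega\sm K}\big(|\nabla^mu|^2+\mu|u-g|^2\big)\dx+\int_K\phi(\kappa_u)\dH\colon\ u=w\text{ a.e.\ in }\Omega\sm O\Big\}\,,
\end{equation}
where $K$ is closed in $\Omega$ and $u\in H^m_{\rm loc}(\Omega\sm K)$. For $m=2$, $\phi(1)=\beta$, $\phi(2)=\alpha$ and $O=\Omega$ this is~\eqref{eq:BZ}.

\begin{theorem}\label{thm:strong}
Let $n,m\ge2$, and assume that $\mu>0$ a.e.\ in $O$ or that $\phi$ is constant. Then \eqref{eq:strong} has a solution $(K,u)$, with $K$ countably $\hn$-rectifiable and $u\in C^{2m-1}(O\sm K)$.

If moreover $\inf_O\mu>0$ or $\mu\equiv0$, then for every $\Omega'\Subset\Omega$ there is $c>0$ such that
\begin{equation}\label{eq:ahlfors}
c\,r^{n-1}\le\hn(K\cap B_r(x))\le c^{-1}r^{n-1}\qquad\text{for }x\in K\cap\Omega',\ r\le c\,.
\end{equation}
\end{theorem}

Some assumption of this kind on $\mu$ and $\phi$ is needed.

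\begin{theorem}\label{thm:counter}
Let $n=m=2$ and $0<\beta<\alpha\le2\beta$. There are a Lipschitz domain $\Omega$, a characteristic function $\mu$ and a piecewise constant $g$ such that neither \eqref{eq:BZ} nor its weak formulation has a minimiser.
\end{theorem}

Both statements come from a description of all sequences with bounded energy. The space $X^m(\Omega)$ of the weak formulation is defined in Section~\ref{sec:prel}.

\begin{theorem}\label{thm:comp}
Let $(u_h)_h\subset X^m(\Omega)$ satisfy
\begin{equation}\label{eq:bound}
\int_\Omega|\nabla^mu_h|^2\dx+\hn(K_{u_h})\le M\,.
\end{equation}
Then there are a subsequence, a set $A$ of finite perimeter in $\Omega$, and $u\in X^m(\Omega)$ vanishing on $A$, such that
\begin{subequations}
\begin{gather}
|u_h|\to\infty\ \text{ a.e.\ in }A\,,\qquad\nabla^ju_h\to\nabla^ju\ \text{ a.e.\ in }\Omega\sm A\ \text{ for }0\le j<m\,,\label{eq:conv}\\
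\int_\Omega|\nabla^mu|^2\dx\le\liminf_{h\to\infty}\int_\Omega|\nabla^mu_h|^2\dx\,,\label{eq:lscbulk}\\
\int_{K_u\sm\partial^*A}\phi(\kappa_u)\dH+\phi(1)\,\hn(\partial^*A)\le\liminf_{h\to\infty}\int_{K_{u_h}}\phi(\kappa_{u_h})\dH\,.\label{eq:lscsurf}
\end{gather}
\end{subequations}
\end{theorem}

The idea of the proof is due to Chambolle and Crismale~\cite{CC21}, who met the same lack of truncations for the Griffith energy. On each cube of a fine grid, and outside a small exceptional set, they compare the function with an element of the finite dimensional kernel of the energy. This yields a limit which may be infinite on a set $A$, and slicing shows that the singular sets pay for the perimeter of $A$. We follow this scheme with polynomials in place of rigid motions.

A new feature is that $\partial^*A$ may be reached at the lowest price $\phi(1)$, as for $u_h=h\max\{x_1,0\}$, whereas resetting the limit to zero on $A$ generally creates a jump, of price $\phi(m)$. This gap is the source of Theorem~\ref{thm:counter}.

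For $m=2$ and sequences bounded in some $L^q$, compactness and semicontinuity are proved in~\cite{CLT96}. Related results without a priori bounds appear in~\cite{Fri20}, where the first gradient is also controlled, and in~\cite{AT}, where brittle plates (the case $n=2$, $\alpha=\beta$) are treated through $GSBD$.

To pass from weak to strong solutions we use the blow-up method of~\cite{DCL}, and of~\cite{BG,CC19} near $\partial O$. Truncation is replaced by the removal of an exceptional set of controlled \emph{perimeter}, a device we borrow from the work on the Griffith energy~\cite{CCI,CCS}. Removing a set, unlike truncating, can be repeated at each order of derivation and in any dimension. We do not address the smoothness of $K$.

\section{Notation and preliminaries}\label{sec:prel}

We write $|E|$ for the Lebesgue measure of $E$, $\chi_E$ for its characteristic function, $\partial^*E$ for its essential boundary in the open set under consideration, and $E^{(1)}$ for its points of density one. Inclusions between singular sets are meant up to $\hn$-null sets. For $\xi\in\Sn$ and $y\in\Pi^\xi:=\xi^\perp$ we set $E\xy:=\{t\colon y+t\xi\in E\}$ and $f\xy(t):=f(y+t\xi)$. If $K$ is countably $\hn$-rectifiable with normal $\nu$ and $\theta\ge0$ is Borel, then
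\begin{equation}\label{eq:area}
\int_{\Pi^\xi}\sum_{t\in K\xy}\theta(y+t\xi)\dH(y)=\int_K\theta\,|\nu\cdot\xi|\dH\,.
\end{equation}
The average of the right-hand side over $\xi$ is a dimensional multiple of $\int_K\theta\dH$.

\medskip
\paragraph{\bf $GSBV$ functions.}
A measurable $f\colon\Omega\to\R$ is in $GSBV(\Omega)$ if all its truncations are in $SBV_{\rm loc}(\Omega)$. Its approximate gradient is denoted by $\nabla f$. Its jump set $J_f$ is the set of points where $f$ has no approximate limit in $[-\infty,\infty]$. This set is countably $\hn$-rectifiable, and $f$ has one-sided traces $\hn$-a.e.\ on it. We use the following facts from~\cite[Sections~3.11 and~4.5]{AFP}.

For every $\xi$ and a.e.\ $y$, the slice $f\xy$ is in $GSBV$, its derivative is $(\nabla f\cdot\xi)\xy$, its jump set is $(J_f)\xy$, and its one-sided limits are the traces of $f$. Conversely, a bounded function is in $SBV$ if its slices in the coordinate directions are in $SBV$, with total variation integrable in $y$. Finally, for Borel $\theta\ge0$ one has the coarea formula
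\begin{equation}\label{eq:coarea}
\int_\R\theta(t)\,\hn\big(\partial^*\{f>t\}\sm J_f\big)\dt=\int_\Omega\theta(f)\,|\nabla f|\dx\,.
\end{equation}

\medskip
\paragraph{\bf The space $X^m$.}
\begin{definition}
We say that $u\in X^m(\Omega)$ if the iterated approximate gradients $\nabla^ju$, $0\le j<m$, are symmetric tensors with components in $GSBV(\Omega)$, if $\nabla^mu\in L^2$, and if the union $K_u$ of the jump sets of these components satisfies $\hn(K_u)<\infty$.
\end{definition}

For $m=2$ the symmetry requirement is empty, and $X^2$ is the class of functions of finite energy used in~\cite{CLT96,CLT97}.

Let $u\in X^m(\Omega)$ and $\xi\in\Sn$. For a.e.\ $y$ the set $(K_u)\xy$ is finite and $(\nabla^mu)\xy\in L^2$. Descending from $j=m-1$ to $j=0$, we find that on each component $I$ of $(\Omega\sm K_u)\xy$
\begin{equation}\label{eq:slices}
(\nabla^ju)\xy\in H^1(I)\,,\qquad\frac{\rm d}{{\rm d}t}(\nabla^ju)\xy=(\nabla^{j+1}u)\xy\,\xi\,.
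\end{equation}
In particular, the traces of $\nabla^ju$ are finite $\hn$-a.e.\ on $K_u$. The following converse holds.

\begin{lemma}\label{le:slicing}
Let $u_0,\dots,u_{m-1}$ be measurable fields of symmetric tensors of orders $0,\dots,m-1$. Assume that for each coordinate direction $\xi$ and a.e.\ $y$ there is a finite set $T_y$ such that:
\begin{itemize}
\item on each component of $\Omega\xy\sm T_y$ the slices of the $u_j$ are in $H^1$, and $u_j'=u_{j+1}\xi$ for $j\le m-2$;
\item $\#T_y+\int|u_{m-1}'|^2\dt$ is bounded by an integrable function of $y$.
\end{itemize}
Then $u_0\in X^m(\Omega)$ and $\nabla^ju_0=u_j$.
\end{lemma}

\begin{proof}
Fix a coordinate cube $Q\subset\Omega$ and a component $f$ of some $u_j$. On each component $I$ of $Q\xy\sm T_y$, Taylor's formula gives $f\xy=P+R$, where $P$ is a polynomial of degree less than $m$ and $|R|+|R'|\le\theta_I:=C\int_I|u_{m-1}'|\dt$. The derivative of the truncation of $f\xy$ at level $L$ vanishes outside $\{|P|\le L+\theta_I\}$. Since $P$ has at most $m$ intervals of monotonicity, the integral of $|P'|$ on this set is at most $2m(L+\theta_I)$.

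Hence the truncated slice is in $SBV(Q\xy)$, with variation at most $CL(\#T_y+1)+C\int|u_{m-1}'|\dt$. It follows that $f\in GSBV(\Omega)$. Its gradient is identified on the slices, and \eqref{eq:area} bounds $\hn(J_f)$.
\end{proof}

\begin{remark}\label{rem:space}
We record four consequences of \eqref{eq:slices} and Lemma~\ref{le:slicing}.
\begin{enumerate}
\item $X^m$ is a vector space, and $K_{u+v}\subset K_u\cup K_v$. If $E$ has finite perimeter, then $\chi_Eu\in X^m$ and $K_{\chi_Eu}\subset K_u\cup\partial^*E$.
\item If $u\in X^m$ has $\nabla^ju\in L^2$ for all $j\le m$ and $\psi\in C^\infty(\R^n)$, then $\psi u\in X^m$ and the Leibniz rule holds.
\item If $u\in X^m$ and $\hn(K_u)=0$, then $u\in H^m_{\rm loc}$.
\item If $(K,u)$ has finite energy in~\eqref{eq:strong}, then $u\in X^m(\Omega)$ and $K_u\subset K$. Indeed, $\int\#K\xy\dH(y)\le\hn(K)$.
\end{enumerate}
\end{remark}

The next inequality plays the role that the Korn--Poincar\'e inequality of~\cite{CCF} has in~\cite{CC21}. Its first order case is a variant of the Poincar\'e inequality of~\cite{DCL}; see also~\cite{Fri18,CCS} for versions with a perimeter bound. We set $q:=2n/(n-1)>2$.

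\begin{proposition}\label{prop:poinc}
Let $Q$ be a ball or a cube of diameter $r$, let $u\in X^m(Q)$, and set $\eta:=\hn(K_u)$. There are a polynomial $P$ of degree less than $m$ and a set $\omega\subset Q$ such that
\begin{gather}
\hn(\partial^*\omega)\le C\eta\,,\qquad|\omega|\le C\eta^{\frac n{n-1}}\,,\label{eq:omega}\\
\|\nabla^j(u-P)\|_{L^q(Q\sm\omega)}\le Cr^{m-j-\frac12}\|\nabla^mu\|_{L^2(Q)}\qquad\text{for }0\le j<m\,.\label{eq:poinc}
\end{gather}
The constant $C$ depends only on $n$ and $m$.
\end{proposition}

\begin{proof}
By scaling we take $r=1$. If $\eta=0$ this is the Sobolev--Poincar\'e inequality, so let $\eta>0$.

Consider first a scalar $f\in GSBV(Q)$ with $\nabla f\in L^2$, $\hn(J_f)\le\eta$ and median $0$. The function $p(t):=\hn(\partial^*\{f>t\}\sm J_f)$ is integrable by~\eqref{eq:coarea}. So the essential infimum $T$ of the set $\{t>0\colon p(t)\le\eta\}$ is finite. By lower semicontinuity $\{f>T\}$ has perimeter at most $2\eta$, and by the relative isoperimetric inequality it has volume at most $C\eta^{n/(n-1)}$.

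For a.e.\ $t\in(0,T)$ we have $p(t)>\eta$, hence $|\{f>t\}|^{(n-1)/n}\le Cp(t)$. With $\bar f:=\min\{f^+,T\}$, Minkowski's inequality and \eqref{eq:coarea} give
\[
\|\bar f\|_{L^q}^2\le\int_0^T2t\,|\{f>t\}|^{\frac{n-1}n}\dt\le C\int_Q\bar f\,|\nabla f|\dx\le C\|\bar f\|_{L^q}\|\nabla f\|_{L^2}\,.
\]
We argue in the same way for $-f$, and find that $\|f\|_{L^q(Q\sm\omega)}\le C\|\nabla f\|_{L^2}$ for a set $\omega$ satisfying~\eqref{eq:omega}.

Now we start from $P=0$, $\omega=\emptyset$, and proceed downwards from $j=m-1$. Suppose that \eqref{eq:omega} holds, and that \eqref{eq:poinc} holds for the orders above $j$. The components of $\chi_{Q\sm\omega}\nabla^j(u-P)$ have jump sets of measure at most $C\eta$, and gradients bounded in $L^2$ by $C\|\nabla^mu\|_{L^2}$. Their medians can be chosen to form a symmetric tensor, which is the $j$-th gradient of a homogeneous polynomial of degree $j$. We add this polynomial to $P$, which leaves the higher derivatives unchanged, and we add to $\omega$ the sets given by the scalar case. Then \eqref{eq:poinc} holds for $j$ too.
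\end{proof}

We shall also use Remez' inequality: if $P$ has degree less than $m$, $B$ is a ball and $E\subset B$ has $|E|\ge c|B|$, then $\sup_B|P|\le C(n,m,c)\sup_E|P|$.

The last lemma of this section says that multiplicities add up when singular points collide. The pairing in its proof is classical in spline theory.

\begin{lemma}\label{le:knots}
Let $k_1,\dots,k_l\ge1$ with $k:=\sum_ik_i<m$. Let $v_h$ be of class $H^m$ on each component of $(-\delta,\delta)\sm\{t_h^1,\dots,t_h^l\}$, and of class $C^{m-k_i-1}$ near $t_h^i$. Assume that $t_h^i\to0$, that $\int|v_h^{(m)}|^2\dt$ is bounded, and that $v_h\to v$ locally uniformly away from $0$. Then the derivatives of $v$ of order less than $m-k$ do not jump at $0$.
\end{lemma}

\begin{proof}
Let $R_h$ be the $m$-fold primitive of the function $v_h^{(m)}$, with zero initial data at $-\delta$. Up to a subsequence, $R_h$ converges in $C^{m-1}$. The function $v_h-R_h$ is piecewise polynomial; let $Q_h$ be its last polynomial minus its first one. Then $Q_h=\sum_iQ_h^i$, with $Q_h^i$ divisible by $(t-t_h^i)^{m-k_i}$. Moreover $Q_h\to Q$, where $Q^{(j)}(0)$ is the jump of $v^{(j)}$ at $0$.

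For polynomials of degree less than $m$, the expression
\[
[f,p]:=\sum_{j=0}^{m-1}(-1)^jf^{(j)}(t)\,p^{(m-1-j)}(t)
\]
does not depend on $t$. Take $k\le s\le m-1$ and $p_h:=t^{s-k}\prod_i(t-t_h^i)^{k_i}$. Evaluating at $t_h^i$ we get $[Q_h^i,p_h]=0$, so $[Q_h,p_h]=0$. In the limit $[Q,t^s]=0$, that is, $Q^{(m-1-s)}(0)=0$.
\end{proof}

\section{The compactness and lower semicontinuity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
We first find a limit in measure by comparison with piecewise polynomials. We then describe it along lines, and deduce closure and lower semicontinuity. We write $U_h:=(u_h,\nabla u_h,\dots,\nabla^{m-1}u_h)$, which takes values in some $\R^N$.

\medskip
\paragraph{\bf Compactness.}
For $k\in\mathbb N$, let $\Omega_k$ be the union of the cubes $Q\subset\Omega$ of the grid of side $1/k$. Proposition~\ref{prop:poinc}, applied to $u_h$ in such a cube, gives a polynomial $P_{h,Q}$ and a set $\omega_{h,Q}$ with
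\[
|\omega_{h,Q}|\le k^{-1}|\omega_{h,Q}|^{\frac{n-1}n}\le Ck^{-1}\hn(K_{u_h}\cap Q)\,.
\]
Let $V_{h,k}:=(P_{h,Q},\dots,\nabla^{m-1}P_{h,Q})$ on $Q$. By \eqref{eq:poinc} and H\"older's inequality,
\[
\sum_Q\int_{Q\sm\omega_{h,Q}}|U_h-V_{h,k}|^2\dx\le CMk^{-2}\,.
\]
Therefore, for every $h$,
\begin{equation}\label{eq:close}
|U_h-V_{h,k}|\le k^{-1/2}\quad\text{outside a set of measure }\delta_k:=CM/k+|\Omega\sm\Omega_k|\,,
\end{equation}
and $\delta_k\to0$.

By a diagonal argument we may assume that, for every $k$ and $Q$, either $(P_{h,Q})_h$ converges, or its norm diverges and the normalised polynomials converge to a nonzero one. In the second case $|P_{h,Q}|\to\infty$ a.e.\ in $Q$. Let $A_k$ be the union of the cubes of this second kind.

We endow $\R^N\cup\{\infty\}$ with the chordal distance. For each $k$ the sequence $(V_{h,k})_h$ converges a.e.\ in $\Omega_k$, so by \eqref{eq:close} the sequence $(U_h)_h$ is Cauchy in measure. Up to a subsequence it converges a.e.\ to some $U$. We set $A:=\{U=\infty\}$.

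Since $(V_{h,k})_h$ is bounded on $\Omega_k\sm A_k$, \eqref{eq:close} gives $|A\sm A_k|\le\delta_k$. It also gives $\limsup_h|\{|u_h|\le L\}\cap A_k|\le\delta_k$ for every $L$. Letting $k\to\infty$, we see that $|u_h|\to\infty$ in measure on $A$, and a.e.\ along a further subsequence. We define $(u^0,\dots,u^{m-1}):=U$ on $\Omega\sm A$, extend these fields by zero on $A$, and set $u:=u^0$.

\medskip
\paragraph{\bf Behaviour along lines.}
Fix $\xi\in\Sn$ and let
\[
\Phi_h(y):=\#(K_{u_h})\xy+\int_{\Omega\xy}|(\nabla^mu_h)\xy|^2\dt\,,\qquad\text{so that}\qquad\int_{\Pi^\xi}\Phi_h\dH\le M\,.
\]
For a.e.\ $y$, the slices of all $u_h$ satisfy~\eqref{eq:slices}, and $(U_h)\xy\to U\xy$ a.e. Take such a $y$, and any subsequence along which $\Phi_h(y)$ is bounded. Extracting again, we may assume that $(K_{u_h})\xy$ consists of a fixed number of points, with fixed multiplicities, and that these points converge. Let $T_y$ be the set of their limits.

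Let $I$ be a component of $\Omega\xy\sm T_y$. On a compact subinterval of $I$, for large $h$, we have $|U_h'|\le|U_h|+|\nabla^mu_h|$ along the line. By Gronwall's lemma, $|U_h(t)|\le C(1+|U_h(s)|)$ for all $s,t$ in this subinterval, with $C$ independent of $h$ and of the subinterval. This leaves two possibilities:
\begin{itemize}
\item $I\subset A\xy$ up to a null set;
\item $I\cap A\xy$ is null, $U\xy\in H^1(I)$, and $(U_h)\xy\to U\xy$ locally uniformly and weakly in $H^1_{\rm loc}(I)$.
\end{itemize}
In both cases $(u^j)'=u^{j+1}\xi$ on $I$ for $j\le m-2$. Furthermore, along the chosen subsequence,
\begin{equation}\label{eq:line}
\#T_y\le\#(K_{u_h})\xy\,,\qquad\int_{\Omega\xy}|(u^{m-1})'|^2\dt\le\liminf_{h\to\infty}\int_{\Omega\xy}|(\nabla^mu_h)\xy\,\xi|^2\dt\,.
\end{equation}

\medskip
\paragraph{\bf Closure.}
For each coordinate direction we choose, on a.e.\ line, a subsequence realising $\liminf_h\Phi_h(y)$. This lower limit is integrable by Fatou's lemma. By \eqref{eq:line} and Lemma~\ref{le:slicing}, $u\in X^m(\Omega)$ and $\nabla^ju=u^j$, which proves~\eqref{eq:conv}. The slices of $\chi_A$ jump only on $T_y$, so $A$ has finite perimeter in $\Omega$.

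\medskip
\paragraph{\bf Lower semicontinuity.}
Fix $\eps>0$. On a.e.\ line we choose a subsequence realising the lower limit of $\int|(\nabla^mu_h)\xy\,\xi|^2\dt+\eps\Phi_h(y)$. Along it $\Phi_h(y)$ is bounded, so \eqref{eq:line} applies. We integrate in $y$ using Fatou's lemma, sum over the coordinate directions and let $\eps\to0$. This gives~\eqref{eq:lscbulk}.

At $\hn$-a.e.\ $x\in K_u$, the jump of $\nabla^{m-\kappa_u(x)}u$ is a nonzero symmetric tensor, so it does not vanish on $(\xi,\dots,\xi)$ for a.e.\ $\xi$. By Fubini's theorem the following holds for a.e.\ $\xi$ and a.e.\ $y$: at each $t\in(K_u)\xy$, the derivative of order $m-\kappa_u(y+t\xi)$ of the scalar function $u\xy$ has a jump.

For such $\xi$ and $y$, let $S_h(y)$ be the sum of $\phi(\kappa_{u_h})$ over $(K_{u_h})\xy$. We choose a subsequence realising $\liminf_h(S_h+\eps\Phi_h)(y)$. Every point of $(K_u\cup\partial^*A)\xy$ lies in $T_y$, so it is the limit of some singular points of $u_h$, with multiplicities $k_1,\dots,k_l$ and $l\ge1$.

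If the point is in $(\partial^*A)\xy$, we simply use $\sum_i\phi(k_i)\ge\phi(1)$. Otherwise both adjacent intervals lie outside $A\xy$, because $u=0$ on $A$. Lemma~\ref{le:knots} then gives $\kappa_u\le\min\{m,\sum_ik_i\}$ at this point, so $\phi(\kappa_u)\le\sum_i\phi(k_i)$ by~\eqref{eq:sub}. Altogether,
\[
\sum_{(K_u\sm\partial^*A)\xy}\phi(\kappa_u)+\phi(1)\,\#(\partial^*A)\xy\le\liminf_{h\to\infty}\,(S_h+\eps\Phi_h)(y)\,.
\]
We integrate in $y$ and in $\xi$, use Fatou's lemma and~\eqref{eq:area}, and let $\eps\to0$. This gives~\eqref{eq:lscsurf}.
\end{proof}

\section{Existence of minimisers for the Blake--Zisserman energy}

\subsection*{Existence of weak solutions}
The weak formulation of \eqref{eq:strong} is the minimisation of
\begin{equation}\label{eq:weak}
F(u):=\int_\Omega\big(|\nabla^mu|^2+\mu|u-g|^2\big)\dx+\int_{K_u}\phi(\kappa_u)\dH
\end{equation}
among the functions $u\in X^m(\Omega)$ with $u=w$ a.e.\ in $\Omega\sm O$.

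\begin{theorem}\label{thm:weak}
If $\mu>0$ a.e.\ in $O$, or if $\phi$ is constant, problem \eqref{eq:weak} has a solution.
\end{theorem}

\begin{proof}
Since $F(w)<\infty$, a minimising sequence satisfies~\eqref{eq:bound}. Let $u$ and $A$ be given by Theorem~\ref{thm:comp}. Up to a null set $A\subset O$, so $u$ is admissible. By Fatou's lemma $\mu=0$ a.e.\ in $A$, and the fidelity term is lower semicontinuous. If $\mu>0$ a.e.\ in $O$, then $A$ is null. If $\phi$ is constant, the left-hand side of \eqref{eq:lscsurf} is at least $\phi(1)\hn(K_u)$. In both cases $F(u)\le\liminf_hF(u_h)$.
\end{proof}

\subsection*{A problem without solutions}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Fix $N\in\mathbb N$ with $\alpha(N-2)>\beta N$, and let $I_j:=(j-\ell/2,j+\ell/2)$ for $j=1,\dots,N$. We take $\ell\le1/(2N)$ so small that no three points $(s_j,j^2)$, with $s_j\in\overline{I_j}$ and distinct indices $j$, are collinear. The domain $\Omega$ is a comb, the union of a base and of $N$ widening teeth:
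\[
R:=(0,N+1)\times(-1,0)\,,\qquad D_j:=\{0\le x_2<2,\ |x_1-j|<\ell(1+x_2)/2\}\,.
\]
We set $O:=\Omega$, $\mu:=\chi_{\{x_2>1\}}$, $g:=0$ on $R$, and $g:=\Lambda j^2$ on $D_j$. The number $\Lambda$ is large, and the constants $C$ below do not depend on it.

Let $u_\lambda:=\lambda x_2$ on $R$ and $u_\lambda:=\min\{\lambda x_2,\Lambda j^2\}$ on $D_j$. For large $\lambda$ this function has one straight crease in each tooth and no other energy. These are strong competitors, and their energy tends to $\beta N\ell$ as $\lambda\to\infty$. So it is enough to show that no $u\in X^2(\Omega)$ has $F(u)\le\beta N\ell$.

Suppose that such a $u$ exists. For $s\in\bigcup_jI_j$, let $f(s)$ be the integral of $|\nabla^2u|^2+\mu|u-g|^2$ on the segment $\sigma_s:=\{s\}\times(-1,2)$, plus the sum of $\phi(\kappa_u)$ over $K_u\cap\sigma_s$. By~\eqref{eq:area}, $\int f\,{\rm d}s\le F(u)$.

\smallskip
\emph{Case 1: for a.e.\ $s$, either $\sigma_s$ meets $K_u$ or $f(s)>\beta$.}
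Then $\beta N\ell\le\int f\,{\rm d}s\le F(u)\le\beta N\ell$, and equality holds throughout. Hence the bulk terms vanish, $K_u$ lies in the strips $I_j\times\R$ and has normal $e_2$, and $u$ is continuous on a.e.\ $\sigma_s$.

In particular $\nabla u$ is constant on a.e.\ horizontal segment contained in $\Omega$. So $\partial_2u$ depends only on $x_2$ in $R$ and in each $D_j$. Almost every vertical segment of $D_j$ outside the strip misses $K_u$, so $u=\Lambda j^2$ on it. As such segments reach every height in $(0,2)$, we get $\partial_2u=0$ in $D_j$.

Integrating along $\sigma_s$, we find $u(s,t)=\Lambda j^2+b(t)$ for $s\in I_j$ and $t\in(-1,0)$, with $b$ independent of $s$ and $j$. This is impossible, since $u(\cdot,t)$ is affine.

\smallskip
\emph{Case 2: for a set of $s$ of positive measure, $\sigma_s$ misses $K_u$ and $f(s)\le\beta$.}
On these segments the fidelity term and the bound on $\nabla^2u$ give $|\partial_2u|\le C$. Since $\mathcal H^1(K_u)\le N\ell\le1/2$, we can choose $t\in(-1,0)$ such that the line $\{x_2=t\}$ misses $K_u$ and $\int|\nabla^2u(s,t)|^2\,{\rm d}s\le2\beta$. By Fubini's theorem we may also require that the horizontal and vertical slices of $(u,\nabla u)$ agree at $(s,t)$ for a.e.\ $s$. On this line the oscillation of $\nabla u$ is at most $C$. So $|\partial_2u(\cdot,t)|\le C$, and $u(\cdot,t)$ is within $C$ of an affine function.

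Now let $s\in I_j$ satisfy $f(s)<\alpha$. As $\alpha\le2\beta$, the segment $\sigma_s$ contains no jump and at most one crease. One of the intervals $(1,3/2)$ and $(3/2,2)$ contains no crease, and there $|u-\Lambda j^2|+|\partial_2u|\le C$. Since $\partial_2u$ is also bounded at height $t$, it is bounded all the way between. Hence $|u(s,t)-\Lambda j^2|\le C$, for a.e.\ such $s$.

By the choice of $\ell$, for large $\Lambda$ this can happen in at most two of the intervals $I_j$. So $F(u)\ge\alpha(N-2)\ell>\beta N\ell$, a contradiction.
\end{proof}

\subsection*{Existence of strong solutions}
The following result requires neither $\mu>0$ nor a constant $\phi$.

\begin{theorem}\label{thm:closed}
Let $u$ be a solution of~\eqref{eq:weak}, and let $K$ be the support in $\Omega$ of the restriction of $\hn$ to $K_u$. Then $\hn(K\triangle K_u)=0$. If $\inf_O\mu>0$ or $\mu\equiv0$, then \eqref{eq:ahlfors} holds.
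\end{theorem}

Fix $\Omega''\Subset\Omega$. All balls below have centre in $\Omega''$ and radius less than $\min\{1,\operatorname{dist}(\Omega'',\partial\Omega)\}$. Let $v:=u-w$, which vanishes outside $O$ and has the same singular set and multiplicities as $u$. We define
\begin{gather*}
E(x,r):=\int_{B_r(x)}|\nabla^mv|^2\,{\rm d}y+\int_{K_u\cap B_r(x)}\phi(\kappa_u)\dH\,,\\
L(x,r):=\min\big\{L\ge0\colon|\{|v|>L\}\cap B_r(x)|\le\tfrac12|B_r|\big\}\,.
\end{gather*}
The median $L(x,r)$ takes the place of the $L^\infty$ bound that we lack. Comparing $u$ with the function that equals $w$ in $B_\rho(x)$ and $u$ elsewhere, and letting $\rho\uparrow r$, we get from $g\in L^{2n}$ that
\begin{equation}\label{eq:upper}
E(x,r)+\int_{B_r(x)}\mu\,|v|^2\,{\rm d}y\le C_0r^{n-1}\,.
\end{equation}

\begin{lemma}\label{le:median}
There is $C_1=C_1(n,m)$ such that for every $\tau\in(0,1/8)$ there is $\eps>0$ with the following property. Let $r\le\eps$ and $\hn(K_u\cap B_r(x))\le\eps r^{n-1}$, and let $P$ be given by Proposition~\ref{prop:poinc} for $v$ in $B_r(x)$. Then
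\[
\sup_{B_r(x)}|P|\le C_1L(x,r)+1\,,\qquad L(x',\tau r)\le C_1L(x,r)+1\quad\text{for }x'\in B_{r/2}(x)\,.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:poinc} and~\eqref{eq:upper}, $\int_{B_r(x)\sm\omega}|v-P|^2\,{\rm d}y\le Cr^{2m+n-1}$. Given $a>0$, for small $\eps$ we thus have $|v-P|\le a$ outside a set of measure $|B_{\tau r}|/4$. Hence $|P|\le L(x,r)+a$ on a quarter of $B_r(x)$, and Remez' inequality gives $|P|\le C_1(L(x,r)+a)$ on the whole ball. Both claims follow with $a:=1/(C_1+1)$.
\end{proof}

\begin{lemma}\label{le:decay}
There is $C_2=C_2(n,m)$ such that for all $\tau\in(0,1/8)$ and $\Lambda\ge1$ there is $\eps>0$ with the following property. If
\begin{equation}\label{eq:good}
r\le\eps\,,\qquad\hn(K_u\cap B_r(x))\le\eps r^{n-1}\,,\qquad r^{1/2}L(x,r)\le\Lambda\,,
\end{equation}
then $E(x,\tau r)\le\max\{C_2\tau^nE(x,r),\,r^{n-1/2}\}$. If $\mu\equiv0$, the last condition in \eqref{eq:good} can be omitted.
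\end{lemma}

\begin{proof}
Suppose that the conclusion fails for balls $B_{r_h}(x_h)$ satisfying \eqref{eq:good} with $\eps=1/h$. Then $E_h:=E(x_h,r_h)>r_h^{n-1/2}$.

\smallskip
\emph{Step 1: blow-up.} We set
\[
s_h^2:=r_h^{2m-n}E_h\,,\qquad c_h:=r_h^{n-1}/E_h\,,\qquad v_h(y):=v(x_h+r_hy)/s_h\,,
\]
and, for $B\subset B_1$,
\[
\mathcal E_h(f,B):=\int_B|\nabla^mf|^2\,{\rm d}y+c_h\int_{K_f\cap B}\phi(\kappa_f)\dH\,.
\]
Then $\mathcal E_h(v_h,B_1)=1$ and $\mathcal E_h(v_h,B_\tau)>C_2\tau^n$. Moreover $c_h\le r_h^{-1/2}$, and $s_h\to0$ by~\eqref{eq:upper}. The numbers $\eta_h:=\hn(K_{v_h}\cap B_1)$ satisfy $\eta_h\to0$ and $c_h\eta_h\le C$. Let $P_h$ and $\omega_h$ be given by Proposition~\ref{prop:poinc} in $B_1$. Then
\begin{equation}\label{eq:small}
c_h\hn(\partial^*\omega_h)\le C\,,\qquad c_h|\omega_h|^{\frac{n-1}n}\le C\,,\qquad c_h|\omega_h|\to0\,.
\end{equation}

Let $O_h:=(O-x_h)/r_h$, which meets $B_1$ because $E_h>0$. Up to a subsequence, one of two cases occurs.
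\begin{itemize}
\item[(a)] $B_{1/2}\subset O_h$ for all $h$. Then we set $H:=\R^n$.
\item[(b)] The sets $O_h$ converge in $B_1$ to a half-space $H$, their boundaries converge uniformly, and $|B_1\sm O_h|\ge c>0$. This uses the $C^1$ regularity of $\partial O$.
\end{itemize}
In case (b), $v_h=0$ on $B_1\sm O_h$, so $(P_h)_h$ is bounded by \eqref{eq:poinc} and Remez' inequality. We may then take $P_h=0$.

Let $z_h:=(v_h-P_h)\chi_{B_1\sm\omega_h}\in X^m(B_1)$. Its derivatives of order less than $m$ are bounded in $L^q$, and $\hn(K_{z_h})\to0$. We apply Theorem~\ref{thm:comp}. The set $A$ is null, and the limit $z$ has $\hn(K_z)=0$. So $z\in H^m(B_1)$, and $z=0$ outside $H$. Since $q>2$, and since \eqref{eq:lscbulk} applies in any open set $B\subset B_1$,
\begin{equation}\label{eq:zconv}
\nabla^jz_h\to\nabla^jz\ \text{ in }L^2\ \text{ for }j<m\,,\qquad\int_B|\nabla^mz|^2\,{\rm d}y\le\liminf_{h\to\infty}\mathcal E_h(v_h,B)\,.
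\end{equation}
The measures
\[
\lambda_h(B):=\int_B|\nabla^mv_h|^2\,{\rm d}y+c_h\hn\big((K_{v_h}\cup\partial^*\omega_h)\cap B\big)
\]
are bounded, and we may assume that they converge weakly$^*$ to some $\lambda$. We fix $\rho\in(1/4,1/2)$ with $\lambda(\partial B_\rho)=0$.

\smallskip
\emph{Step 2: a competitor.} Let $\zeta\in z+C_c^\infty(H\cap B_\rho)$. In case (a) set $\zeta_h:=\zeta$. In case (b) let $\zeta_h$ be a translate of $\zeta$ in the direction of the inner normal to $H$, by an infinitesimal amount chosen so that $\zeta_h=0$ in $B_{3/4}\sm O_h$. In both cases $\zeta_h\to\zeta$ in $H^m(B_{3/4})$.

Fix $0<\delta<1/2-\rho$ and $\psi\in C_c^\infty(B_{\rho+\delta/2};[0,1])$ with $\psi=1$ on $B_\rho$. Choose $\rho_h\in(\rho+\delta/2,\rho+\delta)$ with $\hn(\omega_h^{(1)}\cap\partial B_{\rho_h})\le2|\omega_h|/\delta$, and set
\[
\tilde v_h:=P_h+\psi\zeta_h+(1-\psi)z_h+(v_h-P_h)\chi_{\omega_h\sm B_{\rho_h}}\,.
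\]
By Remark~\ref{rem:space}, $\tilde v_h\in X^m(B_1)$. It equals $v_h$ outside $B_{\rho_h}$, it vanishes outside $O_h$, and
\[
K_{\tilde v_h}\subset\big((K_{v_h}\cup\partial^*\omega_h)\sm B_\rho\big)\cup\big(\omega_h^{(1)}\cap\partial B_{\rho_h}\big)\,.
\]
By~\eqref{eq:small}, the last set gives an infinitesimal contribution to $\mathcal E_h$.

The terms of $\nabla^m\tilde v_h$ in which $\psi$ is differentiated contain a factor $\nabla^j(\zeta_h-z_h)$ with $j<m$. They are supported in the shell $\Sigma:=\overline{B_{\rho+\delta}}\sm B_\rho$, where $\zeta=z$, so they tend to zero in $L^2$ by~\eqref{eq:zconv}. Hence, with $C$ independent of $\delta$,
\begin{equation}\label{eq:competitor}
\limsup_{h\to\infty}\mathcal E_h(\tilde v_h,B_{\rho+\delta})\le\int_{B_\rho}|\nabla^m\zeta|^2\,{\rm d}y+C\int_\Sigma|\nabla^mz|^2\,{\rm d}y+C\lambda(\Sigma)\,.
\end{equation}

\smallskip
\emph{Step 3: lower order terms.} We scale $\tilde v_h$ back, add $w$, and test the minimality of $u$. After division by $E_h$, the cross terms with $\nabla^mw$ are at most $Cr_h^{n/2}E_h^{-1/2}\le Cr_h^{1/4}$.

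For the fidelity term, let $g_h(y):=(g-w)(x_h+r_hy)$ and $b_h:=s_hP_h-g_h$. By Lemma~\ref{le:median} and because $g\in L^{2n}$,
\begin{equation}\label{eq:bh}
r_h^{1/2}\|s_hP_h\|_{L^\infty(B_1)}\le C\,,\qquad r_h^{1/2}\|g_h\|_{L^{2n}(B_1)}\to0\,.
\end{equation}
This is the only use of the bound on $L(x_h,r_h)$. In $B_{\rho_h}$ we have $s_h\tilde v_h-g_h=b_h+s_h(\psi\zeta_h+(1-\psi)z_h)$, while $s_hv_h-g_h=b_h+s_hz_h$ outside $\omega_h$. Since $\zeta_h$ and $z_h$ are bounded in $L^2$, the increase of the fidelity term, divided by $E_h$, is at most
\[
Cr_hc_h\Big(\int_{\omega_h}|b_h|^2\,{\rm d}y+s_h\|b_h\|_{L^2(B_1)}+s_h^2\Big)
\le C\Big(c_h|\omega_h|+c_h|\omega_h|^{\frac{n-1}n}\,r_h\|g_h\|_{L^{2n}}^2+s_h\Big)\,.
\]
This tends to zero by \eqref{eq:small} and~\eqref{eq:bh}. Therefore $\mathcal E_h(v_h,B_{\rho+\delta})\le\mathcal E_h(\tilde v_h,B_{\rho+\delta})+o(1)$. Letting $h\to\infty$ and then $\delta\to0$ in~\eqref{eq:competitor}, we obtain
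\begin{equation}\label{eq:limitmin}
\limsup_{h\to\infty}\mathcal E_h(v_h,B_\rho)\le\int_{B_\rho}|\nabla^m\zeta|^2\,{\rm d}y\,.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} By \eqref{eq:zconv} and~\eqref{eq:limitmin}, $\Delta^mz=0$ in $H\cap B_\rho$. Since $z\in H^m(B_1)$ vanishes outside $H$, it has zero Dirichlet data on $\partial H$. The interior and boundary estimates for the polyharmonic equation~\cite{ADN} give
\[
\|\nabla^mz\|_{L^\infty(B_{1/8})}^2\le C_3\int_{B_{1/4}}|\nabla^mz|^2\,{\rm d}y\le C_3\,,
\]
with $C_3=C_3(n,m)$. Taking $\zeta=z$ in~\eqref{eq:limitmin} and $B=B_\rho\sm\overline{B_\tau}$ in~\eqref{eq:zconv}, we get
\[
\limsup_{h\to\infty}\mathcal E_h(v_h,B_\tau)\le\int_{B_\tau}|\nabla^mz|^2\,{\rm d}y\le C_3|B_1|\,\tau^n\,.
\]
This is a contradiction if $C_2>C_3|B_1|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $\Omega'\Subset\Omega''$ and $\Lambda\ge1$. We fix $\tau<1/8$ with $C_1\tau^{1/2}\le1/2$ and $C_2\tau\le1/2$. We then fix $\eps\le\min\{1/4,\operatorname{dist}(\Omega',\partial\Omega'')\}$ for which both lemmas hold. Write $e(x,r):=r^{1-n}E(x,r)$ and $l(x,r):=r^{1/2}L(x,r)$. The first two conditions in \eqref{eq:good} imply
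\begin{equation}\label{eq:iterl}
l(x',\tau r)\le\tfrac12\,l(x,r)+r^{1/2}\qquad\text{for }x'\in B_{r/2}(x)\,,
\end{equation}
and the three together imply
\begin{equation}\label{eq:itere}
e(x,\tau r)\le\max\big\{\tfrac12\,e(x,r),\,\tau^{1-n}r^{1/2}\big\}\,.
\end{equation}
Choose $k_0\in\mathbb N$ and $r_0\le\eps$ such that $2^{-k_0}C_0$ and $\tau^{1-n}r_0^{1/2}$ are at most $\eps\phi(1)$, and set $\eps_0:=\eps\tau^{(k_0+1)(n-1)}$. We claim that, for $x\in\Omega'$ and $r\le r_0$,
\begin{equation}\label{eq:elim}
\hn(K_u\cap B_r(x))\le\eps_0r^{n-1}\ \text{ and }\ l(x,r)\le\Lambda\quad\Longrightarrow\quad x\notin K\,.
\end{equation}

Let $x'\in B_{r/2}(x)$. We check by induction that $(x',\tau^kr)$ satisfies \eqref{eq:good} for all $k\ge1$. The bound on $l$ propagates by~\eqref{eq:iterl}. The bound on the area follows from the choice of $\eps_0$ as long as $k\le k_0+1$. For larger $k$, \eqref{eq:upper} and \eqref{eq:itere} give
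\[
e(x',\tau^kr)\le\max\{2^{1-k}C_0,\,\tau^{1-n}r^{1/2}\}\le\eps\phi(1)\,,
\]
which again bounds the area. Thus \eqref{eq:itere} applies at all these scales, and $e(x',\tau^kr)\to0$. So $K_u$ has $(n{-}1)$-dimensional density zero at every point of $B_{r/2}(x)$. Since $K_u$ is rectifiable, $\hn(K_u\cap B_{r/2}(x))=0$, and the claim is proved.

At $\hn$-a.e.\ $x\in\Omega'\sm K_u$ the set $K_u$ has density zero \cite[Theorem~2.56]{AFP}. At such a point \eqref{eq:iterl} holds with $x'=x$ for all small $r$, so $l(x,\tau^kr)\to0$ as $k\to\infty$. By~\eqref{eq:elim}, $x\notin K$. As $\Omega'$ is arbitrary, $\hn(K\sm K_u)=0$. The equality $\hn(K_u\sm K)=0$ holds by the definition of support.

If $\inf_O\mu>0$, then \eqref{eq:upper} and Chebyshev's inequality give $l(x,r)\le\Lambda$ in all balls, for a suitable $\Lambda$. If $\mu\equiv0$, no condition on $l$ is needed. In both cases \eqref{eq:elim} yields the lower bound in~\eqref{eq:ahlfors}, and the upper bound follows from~\eqref{eq:upper}.
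\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $u$ be given by Theorem~\ref{thm:weak}, and $K$ by Theorem~\ref{thm:closed}. By Remark~\ref{rem:space}(3), $u\in H^m_{\rm loc}(\Omega\sm K)$, and the energy of $(K,u)$ in \eqref{eq:strong} equals $F(u)$. By Remark~\ref{rem:space}(4), any other pair $(K',u')$ of finite energy has energy at least $F(u')\ge F(u)$. Hence $(K,u)$ solves~\eqref{eq:strong}.

In $O\sm K$ we have $(-\Delta)^mu+\mu(u-g)=0$. Elliptic regularity gives $u\in W^{2m,2n}_{\rm loc}(O\sm K)\subset C^{2m-1}(O\sm K)$.
\end{proof}

\begin{remark}
For $m=2$ and $O=\Omega$, a minimising triple for \eqref{eq:BZ} is obtained by taking as $K_0$ the set of points of $K$ where $u$ has no finite approximate limit, and $K_1:=K\sm K_0$. Indeed, the traces of $u$ on $K$ are finite $\hn$-a.e., so $K_0$ coincides with $J_u$ up to a null set.
\end{remark}

\end{document}
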